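\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumptions}{Assumptions}

\DeclareMathOperator{\im}{Im}
\newcommand{\G}{\mathbb{G}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\lb}{\lambda}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A.C. spectrum on amenable groups]
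{Absolutely Continuous Spectrum for random Schr\"odinger operators on amenable groups of large growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Anderson model with Cauchy distributed potential on Cayley graphs. There is an absolute constant $d_0$ with the following property. On every Cayley graph of every amenable group that does not have polynomial growth of degree at most $d_0$, the model has an interval of purely absolutely continuous spectrum at all small disorders. This includes all groups of intermediate growth. It also includes the lamplighter graph, where the spectrum without disorder is pure point. The same proof covers all non-elementary hyperbolic groups.
\end{abstract}

\maketitle

\section{Introduction}

The graphs in this paper are given by a group $\G$ with unit $o$ and a finite symmetric generating set $S$, the neighbors of $x\in\G$ being the elements $xs$, $s\in S$. On $\ell^2(\G)$ we consider the adjacency operator and the Anderson model,
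\begin{equation}
(\Delta u)(x)=\sum_{s\in S}u(xs),\qquad H_\lb=\Delta+\lb V .
\end{equation}
Here $\lb>0$, and the $V(x)$ are independent, identically distributed real random variables. Let $\mu$ be the spectral measure of $\Delta$ at $\delta_o$. The top of its support is $E_+=\|\Delta\|$.

For large $\lb$ the spectrum is pure point \cite{AM}. The basic question at small $\lb$ is which geometries allow absolutely continuous (a.c.) spectrum. It was found first on regular trees \cite{Kl,ASW,FHS,AW}, and then on trees of finite cone type and on tree-strips \cite{KLW,KS,Sad1}. Sadel \cite{Sad2} treated the Fibonacci and related tree-strips. He suggested that hyperbolicity is responsible for these results and that they extend to much more general hyperbolic graphs. Two recent preprints leave the tree-like setting. Becker and Oltman \cite{BO} treat the hyperbolic square lattice and its products with $\ZZ^d$, and \cite{OAI} treats $\ZZ^d$, $d\ge3$, with uniformly distributed potential.

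Each of these proofs uses a special feature of the graph. On trees it is a recursion, in \cite{BO} it is exponential growth together with a spectral gap, and in \cite{OAI} it is Fourier analysis together with a multiscale construction on boxes. A general amenable group has none of these features, and $\Delta$ need not have any a.c.\ spectrum to be perturbed. To our knowledge, $\ZZ^d$ is the only amenable Cayley graph on which a.c.\ spectrum has been obtained. We show that on amenable groups no geometric property is needed other than enough volume growth.

Let $\Nn_d$ be the set of finitely generated subgroups of $\G$ that have polynomial growth of degree at most $d$. It includes the finite subgroups.

\begin{assumptions}$ $
\begin{enumerate}
\item[{\rm (V)}] $V(x)$ has the Cauchy density $\frac1\pi(1+v^2)^{-1}$.
\item[{\rm (A$_d$)}] $\displaystyle \inf_{n\ge1}\ \sup_{N\in\Nn_d}\ E_+^{-2n}\sum_{y\in N}\Delta^{2n}(o,y)=0$.
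\end{enumerate}
\end{assumptions}

\begin{prop}\label{prop-ex}
Assumption {\rm (A$_d$)} holds for every generating set $S$ if
\begin{enumerate}[{\rm (i)}]
\item $\G$ is amenable and does not have polynomial growth of degree at most $d$, or
\item $\G$ is a non-elementary hyperbolic group.
\end{enumerate}
\end{prop}

We say that $H_\lb$ is \emph{delocalized} in an interval $I$ if, almost surely, $I\subset\sigma(H_\lb)$ and the spectrum in $I$ is purely absolutely continuous.

\begin{theorem}\label{th-main}
There is an absolute constant $d_0$ such that {\rm (V)} and {\rm (A$_{d_0}$)} imply the following.
\begin{enumerate}[{\rm (i)}]
\item For all sufficiently small $\lb>0$, $H_\lb$ is delocalized in a non-random interval of length $2\lb$.
\item There is $\tau>0$ with the following property. If $I\subset(E_+-2\tau,E_+)$ is a compact interval near which $\mu$ has a continuous positive density, then $H_\lb$ is delocalized in $I$ for all sufficiently small $\lb>0$.
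\end{enumerate}
In particular this holds on every amenable Cayley graph of superpolynomial growth, and on every Cayley graph of polynomial growth of degree larger than $d_0$.
\end{theorem}

\begin{remark}\rm
The theorem applies to all groups of intermediate growth and to all solvable groups of exponential growth. On the Cayley graph of $\ZZ_2\wr\ZZ$ studied in \cite{GZ}, $\Delta$ has pure point spectrum, so there the a.c.\ spectrum is created by the disorder. For percolation, a phase transition on all Cayley graphs of superpolynomial growth was established in \cite{DGRSY}.

The proof uses the Cauchy distribution in an essential way and gives no value for $d_0$. It does not decide the growth degrees between $3$ and $d_0$, nor the non-amenable groups that violate (A$_{d_0}$).
\end{remark}

Theorem~\ref{th-main} comes from a criterion at fixed energy that involves only the free operator. For $E\in\RR$ and $L\ge1$ put
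\begin{equation}\label{eq-psi}
\psi=(\Delta-E-i\lb)^{-1}\delta_o,\qquad \gamma=\im\psi(o)=\lb\|\psi\|^2,\qquad P=\one_{[E-L\lb,E+L\lb]}(\Delta).
\end{equation}
We write $R(x,y;z)=\langle\delta_x,(H_\lb-z)^{-1}\delta_y\rangle$.

\begin{theorem}\label{th-main2}
There are $\eps_0>0$ and, for each $L\ge1$, numbers $d(L)$ and $\eps(L)>0$, all independent of $\G$, $S$ and $\lb$, such that the following holds under {\rm (V)}. Suppose that every $E$ in a bounded interval $I$ satisfies
\begin{equation}\label{eq-adm}
\|(1-P)\psi\|\le\eps_0\|\psi\|\qquad\text{and}\qquad\|\one_NP\|\le\eps(L)\quad\text{for all }N\in\Nn_{d(L)} .
\end{equation}
Then $\PP(\im R(o,o;E+i0)>0)\ge\frac12$ for almost every $E\in I$.
\end{theorem}

The passage to the spectral type follows known lines \cite{SW,JL}.

\begin{proof}[Proof of Theorem~\ref{th-main}]
By Lemma~\ref{lem-adm} below, Theorem~\ref{th-main2} applies to intervals $I$ as in (i) and (ii). The function $R(o,x;\cdot)$ is a linear combination of Herglotz functions. It is not identically zero, because the leading term of its Neumann series as $z\to i\infty$ counts the geodesics from $o$ to $x$. Hence, for almost every $E\in I$, all boundary values $R(x,y)=R(x,y;E+i0)$ are almost surely finite and non-zero. Fix such an $E$ for which the conclusion of Theorem~\ref{th-main2} holds.

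The group is infinite by (A$_{d_0}$). By ergodicity, almost surely $\im R(x,x)>0$ for some $x$. Adding $v$ to the potential at this $x$ changes $R(o,o)$ by $-R(o,x)^2/(v^{-1}+R(x,x))$. So $R(o,o)$ moves injectively along a circle and is real for at most two values of $v$. By Fubini's theorem, $\im R(o,o)>0$ almost surely.

Now write $R(o,o;z)=(\lb V(o)-\Sigma(z))^{-1}$, where $\Sigma$ does not depend on $V(o)$. Consider the set of $E\in I$ for which $\Sigma(E+i0)$ does not exist in the open upper half plane. It is almost surely a Lebesgue null set, it does not depend on $V(o)$, and it carries the singular part in $I$ of the spectral measure of $\delta_o$. By spectral averaging over $V(o)$, this singular part vanishes almost surely. The same holds at every vertex. Since the a.c.\ density is positive almost everywhere in $I$, we also have $I\subset\sigma(H_\lb)$.
\end{proof}

To prove Theorem~\ref{th-main2} we start from the free resolvent at $E+i\lb$ and gradually exchange the imaginary part of the energy for disorder. By Lloyd's formula \cite{Ll} the resolvent is then a martingale. Exchanges of this type are used in \cite{vSW,OAI}, and Sabot \cite{Sab} gives a Brownian interpolation for Cauchy potentials. A row of the resolvent keeps its norm as long as it is \emph{flat}, meaning that its mass sits on very small entries. We show that most rows become flatter at a fixed exponential rate.

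The main obstacle is that rare bad regions, of which we have no geometric control, might trap a little mass at every scale. Our main tool is a convex control problem that measures the cost of keeping a row flat. By duality, its value hardly fluctuates, whatever the potential revealed so far. This gives a dichotomy: nearly all rows stay flat, or nearly none do. An entropy inequality shows that the first case occurs unless the resolvent has many triangles of comparable entries. Many triangles would produce an approximate group, and \eqref{eq-adm} excludes this by the theorem of Breuillard, Green and Tao \cite{BGT}. This last step is modelled on the flattening argument of Bourgain and Gamburd \cite{BG}.

Section~\ref{sec-free} treats the free operator and Section~\ref{sec-flow} sets up the martingale. The control problem is analyzed in Section~\ref{sec-cost}. Section~\ref{sec-conc} contains the dichotomy and the bound on triangles, and Section~\ref{sec-end} the induction. Two It\^o estimates and a fact about positive definite functions are proved in the appendices. The letter $C$ denotes absolute constants.

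\section{The unperturbed Green's function}\label{sec-free}

\begin{proof}[Proof of Proposition~\ref{prop-ex}]
(i) By Kesten's theorem $E_+=|S|$. So the expression in (A$_d$) is the probability that simple random walk on the Schreier graph $N\backslash\G$ returns at time $2n$. This graph is connected and $|S|$-regular. It is infinite, since otherwise $\G\in\Nn_d$. The return probability is therefore at most $c\,n^{-1/2}$ with $c$ depending only on $|S|$, see \cite[\S14]{Woe}.

(ii) In a hyperbolic group the members of $\Nn_d$ are finite or virtually cyclic. Finite subgroups have bounded order, and the stable lengths of elements of infinite order are bounded below \cite[III.$\Gamma$.3]{BH}. Hence each $N\in\Nn_d$ has a cyclic subgroup of bounded index and meets the ball of radius $2n$ in $O(n)$ points, uniformly in $N$. Finally $\Delta^{2n}(o,y)\le\Delta^{2n}(o,o)=O(E_+^{2n}n^{-3/2})$ by \cite{Gou}.
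\end{proof}

\begin{lemma}\label{lem-adm}
Let $\eps_0,d(\cdot),\eps(\cdot)$ be as in Theorem~\ref{th-main2}. There is an absolute constant $L$ such that {\rm (A$_{d_0}$)} with $d_0=d(L)$ implies the following for some $\tau>0$. For all small $\lb$, \eqref{eq-adm} holds on an interval of length $2\lb$. If $I$ is as in Theorem~\ref{th-main}{\rm (ii)}, then \eqref{eq-adm} holds on $I$ for all small $\lb$.
\end{lemma}

\begin{proof}
Given $L$, choose $n$ such that the supremum in (A$_{d_0}$) is at most $\eps(L)^2/2$. Then choose $\tau$ so small that $\one_{[E_+-3\tau,E_+]}(\Delta)\le2(\Delta/E_+)^{2n}$. By the Schur test, $\|\one_NP\one_N\|\le\eps(L)^2$ whenever $E-L\lb\ge E_+-3\tau$. For small $\lb$ this covers all energies considered below, so only the first condition in \eqref{eq-adm} remains. On an interval as in (ii), $\|(1-P)\psi\|^2/\|\psi\|^2$ converges uniformly to $1-\frac2\pi\arctan L\le 1/L$ as $\lb\to0$.

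In general, let $m(E)=\mu([E-\lb,E+\lb])$ and let $E_0$ maximize $(E-E_++2\tau)_+^2\,m(E)$. Put $\sigma=E_0-E_++2\tau$. For $\lb\le\tau$ we can cover $[E_+-\tau,E_+]$ by at most $\tau/\lb$ intervals of length $2\lb$ centered in it. Hence
\[
\sigma^2m(E_0)\ge c\lb,\qquad c=\tau\mu([E_+-\tau,E_+])>0 .
\]
In particular $\sigma/\lb\to\infty$ as $\lb\to0$. By maximality, $m\le4m(E_0)$ within distance $\sigma/2$ of $E_0$. For $|E-E_0|\le\lb$ it follows that
\[
\|\psi\|^2\ge\frac{m(E_0)}{5\lb^2},\qquad\|(1-P)\psi\|^2\le\frac{Cm(E_0)}{L\lb^2}+\frac C{\sigma^2}.
\]
The ratio is at most $C/L+C\lb/c$. So $L=C\eps_0^{-2}$ works in both cases.
\end{proof}

The next lemma shows that the free Green's function is flat.

\begin{lemma}\label{lem-flat0}
For $L\ge1$ and $\theta>0$ there are $d$ and $\eps>0$, depending only on $L$ and $\theta$, such that $\sup_{N\in\Nn_d}\|\one_NP\|\le\eps$ implies
\[
\|\psi\,\one_{|\psi|>\theta\gamma}\|\le2\|(1-P)\psi\|+\theta\|\psi\| .
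\]
\end{lemma}

\begin{proof}
Split $\gamma^{-1}(a-E-i\lb)^{-1}\one_{|a-E|\le L\lb}$ into the positive and negative parts of its real part, and its imaginary part. This gives $P\psi/\gamma=u_1-u_2+iu_3$ with real positive definite functions $u_k$ in the range of $P$. They satisfy $u_k(o)\le L+1$ and $\|u_k\|\le\|\psi\|/\gamma$.

Let $W=\{|u_k|>\theta/6\}$ and suppose that $\|u_k\one_W\|>\theta\|\psi\|/(6\gamma)$. Then $|W|$ is comparable to $\|\psi\|^2/\gamma^2$, and Lemma~\ref{lem-group} applies to the positive definite function $u_k^2$. It yields $N\in\Nn_d$ and $x$ with $\|\one_{xN}u_k\|\ge c\|\psi\|/\gamma$, where $c$ and $d$ depend only on $L$ and $\theta$. Since $\|\one_{xN}P\|=\|\one_NP\|$, this is impossible for $\eps<c$.

So $\psi$ is the sum of a function bounded by $\theta\gamma/2$ and a remainder of norm at most $\|(1-P)\psi\|+\theta\|\psi\|/2$. Where $|\psi|>\theta\gamma$, the remainder has modulus at least $|\psi|/2$.
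\end{proof}

\section{A flow for the Green's functions}\label{sec-flow}

Let $\Pi$ be a Poisson process of points $(s,w,v)\in(0,\infty)\times\G\times\RR$ with intensity $\lb e^{-s}ds\,dv/(\pi v^2)$ at each site $w$. Let $\Ff_t$ be its filtration and $\widetilde\Pi$ the compensated measure. Let $V_t(w)$ be the principal value sum of the marks $v$ at $w$ up to time $t$. The increments $V_t(w)-V_s(w)$ are independent Cauchy variables of width $\lb e^{-s}-\lb e^{-t}$, and we may take $\lb V=V_\infty$.

Lloyd's formula says that averaging a resolvent at $z$, $\im z>0$, over added independent Cauchy potentials of width $\sigma$ replaces $z$ by $z+i\sigma$. It holds for any real background potential. For finitely many sites it is the residue theorem, and the general case follows by strong resolvent convergence. Fix $E$ and put, with $\gamma$ from \eqref{eq-psi},
\[
G_t=\gamma^{-1}(\Delta+V_t-E-i\lb e^{-t})^{-1},\qquad\eta_t=\gamma\lb e^{-t},\qquad\|u\|_t^2=\eta_t\sum_y|u(y)|^2 .
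\]
Then $G_t$ is a martingale of complex symmetric matrices. We usually omit $t$. \emph{From now on, norms and scalar products of vectors at time $t$ are those of $\|\cdot\|_t$.} Define
\[
G_x=G\delta_x,\quad\Gamma_x=\im G(x,x),\quad B(x,y)=\frac{|G(x,y)|^2}{\Gamma_x\Gamma_y},\quad Z(x,y)=-\log B(x,y).
\]
The normalization gives $\Gamma_x(0)=\E\Gamma_x(t)=1$. From $\eta G^*G=\im G$ and the operator bound $\|G\|\le1/\eta$ we get
\begin{equation}\label{eq-ward}
\|G_x\|^2=\Gamma_x,\qquad\eta\sum_y\Gamma_yB(x,y)=1,\qquad\eta\sum_w|\langle\chi,G_w\rangle|^2\le\|\chi\|^2 .
\end{equation}

We label marks by $r=1/(\gamma v)$. The intensity becomes $\eta_s\,ds\,d\nu$, where $\int\cdot\,d\nu=\sum_w\int\cdot\,\frac{dr}\pi$. The symbol $D=D_{w,r}$ denotes the change of a quantity when $v$ is added to the potential at $w$, and a prime denotes the new value. Thus
\[
DG(x,y)=\zeta\,G(x,w)G(w,y),\qquad\zeta=\zeta(w,r)=\frac{-1}{r+G(w,w)} .
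\]
Put $\kappa=|\zeta|\Gamma_w\le1$ and $a_y=\|DG_y\|/\|G_y\|=\kappa\sqrt{B(y,w)}$. Then
\begin{equation}\label{eq-kappa}
\int\kappa^2\,\frac{dr}\pi=\Gamma_w,\qquad\eta\int a_y^2\,d\nu=1 .
\end{equation}

We use the Clark--Ocone formula \cite{LP}. It states that a square integrable functional $Y$ of $\Pi$ equals $\E Y+\int\E[DY|\Ff_{s-}]\,d\widetilde\Pi$, where $DY$ is the effect of adding the point $(s,w,r)$. Stochastic integrands are always evaluated at $s-$.

For a finitely supported vector $\varphi$ at time $s$ let $u_t=U_{s,t}\varphi=G_tG_s^{-1}\varphi$. This is a finite combination of rows of $G_t$, so
\begin{equation}\label{eq-U}
\E[\|u_t\|^2|\Ff_s]=\|\varphi\|^2,\qquad Du_t=\zeta u_t(w)G_w,\qquad u_t=\varphi+\int_s^t\zeta u(w)G_w\,d\widetilde\Pi .
\end{equation}
Here $D$ refers to points added in $(s,t]$. By the first identity, $U_{s,t}$ extends to all $\Ff_s$-measurable $\varphi\in\ell^2(\G)$. The other two identities persist. For the second, note that null sets are preserved by adding almost any point. The third follows from the It\^o isometry, which gives
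\begin{equation}\label{eq-iso}
\E\Big\|\int_s^t\zeta\,\xi(w)G_w\,d\widetilde\Pi\Big\|^2\le\int_s^t\E\|\xi_{s'}\|^2\,ds'
\end{equation}
for predictable $\xi$.

The following two lemmas are proved in Appendix~\ref{app-ito}. The first says that flatness deteriorates at most at an absolute exponential rate.

\begin{lemma}\label{lem-prop}
Let $0<\theta\le1$ and $|\varphi(y)|^2\le b\,\Gamma_y(s)$ for all $y$. Then, for any potential at time $s$, the vector $u=U_{s,t}\varphi$ satisfies
\[
\E\big[\|u\,\one_{|u|^2>\theta^2\Gamma}\|^2\,\big|\,\Ff_s\big]\le2e^{C(t-s)}(b/\theta^2)^{1/8}\|\varphi\|^2 .
\]
\end{lemma}

For the second, give the triple $(x_0,x_1,x_2)$ with $x_0=o$ the weight
\[
\eta^2\,|G(x_0,x_1)|^2\,|G(x_1,x_2)|^2/\Gamma_{x_1}.
\]
Together with $\PP$ this defines a probability measure $\bP_t$, with expectation $\bE_t$. Write $Z_{ik}=Z(x_i,x_k)$ and $Z^*=(Z_{01})_++(Z_{12})_+$.

We often use \emph{mass transport}: $\sum_y\E F(o,y)=\sum_y\E F(y,o)$ for $F\ge0$ covariant under left translations. It shows that, for covariant observables, we may equally put $x_1$ or $x_2$ at $o$. In particular $\bP_t$ is symmetric under $x_0\leftrightarrow x_2$, and the environment seen from each $x_i$ has law $\Gamma_o\,d\PP$.

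\begin{lemma}\label{lem-ent}
Let $f$ be a bounded $C^2$ function that vanishes near $+\infty$, with $-1\le f'\le0$ and $|f''|\le2$. Then for $t<t'$
\[
\bE_{t'}f(Z_{01})-\bE_tf(Z_{01})\le\int_t^{t'}\Big(\bE_s\big[f(Z_{02}\wedge Z^*)-f(Z_{01})\big]+C\Big)\,ds .
\]
\end{lemma}

\section{The proper cost functionals}\label{sec-cost}

For large constants $q$ and $\ell$ put
\[
\ell_j=2^j\ell,\qquad T_j=e^{\ell_j},\qquad\theta_j=T_j^{-q/4}.
\]
A \emph{schedule} consists of times $0=t_0<\dots<t_J\le t_{J+1}$ with $t_{j+1}-t_j\le2\ell_j$, and of levels $z_j\ge q\ell_j$, $0\le j\le J$. On the block $[t_j,t_{j+1}]$ we have $\eta_0/\eta_t\le T_j^4$. Finitely many losses $T_j^C$ occur below, with exponents that do not depend on $q$. We fix the absolute constant $q$ so that $T_j^{C-q/32}\le T_j^{-4}$ for all of them. The constant $\ell$ is chosen in Section~\ref{sec-end}.

A vector $\varphi$ at time $t_j$ is called \emph{flat} if $\|\varphi\|^2\le2$ and $|\varphi(y)|^2\le2e^{-z_j}\Gamma_y$ for all $y$. On block $j$ we write $u^\sharp=u\,\one_{|u|^2>\theta_j^2\Gamma}$. By Lemma~\ref{lem-prop},
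\begin{equation}\label{eq-sharp}
\E\big[\|(U_{t_j,t}\varphi)^\sharp\|^2\,\big|\,\Ff_{t_j}\big]\le T_j^{C-q/16}\qquad\text{for flat $\varphi$ and $t_j\le t\le t_{j+1}$}.
\end{equation}

We need to follow two rows at once. So we allow vectors with values in $\CC^2$, and apply $U$, $\sharp$, flatness and all pointwise bounds to each component. Let $\Psi\ge0$ be a convex $1$-Lipschitz function of such a vector at time $t_{J+1}$, with $\Psi(0)=0$. For a function $F$ of this type, the Moreau envelope $F^T(u)=\inf_{u'}(F(u')+T\|u-u'\|^2)$ is again of this type. Moreover $0\le F-F^T\le1/(4T)$, and the gradient of $F^T$ is $2T$-Lipschitz. Let $\rho_k$ be the envelope of the norm at time $t_k$, with parameter $T_k$. Let $g_{J+1}$ be the envelope of $\Psi$, with parameter $T_{J+1}$.

Now let $j\le J$, and start the flow at time $t_j$ from an arbitrary real potential $V$. A \emph{control} consists, for each $k=j,\dots,J$, of
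\begin{itemize}
\item an $\Ff_{t_k}$-measurable function $\alpha_k$ on $\G$ with $|\alpha_k|^2\le2e^{-z_k}$, and
\item a predictable function $\beta_t$ on $\G$, $t_k<t\le t_{k+1}$, with $|\beta_t|\le\theta_k$.
\end{itemize}
All of them are required to vanish outside some non-random finite set. Note that $|\alpha_k|\le\theta_k$, and that the set of controls does not depend on $V$. On block $k$ define
\[
v^k_t=\alpha_k\sqrt{\Gamma(t_k)}+\int_{t_k}^t\beta(w)\sqrt{\Gamma_w}\,\zeta G_w\,d\widetilde\Pi .
\]
With the convention $v^{j-1}_{t_j}=u$, let $g_j(V,u)$ be the infimum over all controls of
\begin{equation}\label{eq-cost}
\E\Big[\sum_{k=j}^J\Big(\rho_k(v^k_{t_k}-v^{k-1}_{t_k})+T_k^5\int_{t_k}^{t_{k+1}}\|v^k_t-\beta_t\sqrt\Gamma\|^2dt\Big)+g_{J+1}(v^J_{t_{J+1}})\Big].
\end{equation}
The first term is the price of flattening the vector at time $t_k$. The second forces $v^k$ to follow the evolution \eqref{eq-U}. Indeed, put $r_k^2=\E[\int_{t_k}^{t_{k+1}}\|v^k_t-\beta_t\sqrt\Gamma\|^2dt\,|\,\Ff_{t_k}]$. Then \eqref{eq-iso} and Gronwall's lemma give, on block $k$,
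\begin{equation}\label{eq-gron}
\E\big[\|v^k_t-U_{t_k,t}v^k_{t_k}\|^2\,\big|\,\Ff_{t_k}\big]^{1/2}\le\sqrt2\,T_k^2r_k\le T_k^5r_k^2+\frac1{2T_k}.
\end{equation}

The function $g_j$ is $1$-Lipschitz in $u$, and the zero control shows $0\le g_j\le\|u\|$. For a fixed finite support, \eqref{eq-cost} is continuous in the control with respect to the $L^2$ norm. So the infimum may be taken over a countable family independent of $(V,u)$, and nearly optimal controls can be selected measurably. As $\Pi$ has independent increments, the principle of dynamic programming holds: $g_j(V,u)$ is the infimum, over the controls of block $j$, of the cost of that block plus $\E g_{j+1}(V_{t_{j+1}},v^j_{t_{j+1}})$.

\begin{lemma}\label{lem-dp}
If $j\le J$ and $\varphi$ is flat at time $t_j$, then
\[
\big|g_j(V,u)-\E\,g_{j+1}(V_{t_{j+1}},U_{t_j,t_{j+1}}\varphi)\big|\le\|u-\varphi\|+1/T_j .
\]
\end{lemma}

\begin{proof}
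Let $u_t=U_{t_j,t}\varphi$. For any control, \eqref{eq-U} and \eqref{eq-gron} give
\[
\E\|v^j_{t_{j+1}}-u_{t_{j+1}}\|\le\|u-\varphi\|+\rho_j(v^j_{t_j}-u)+T_j^5r_j^2+1/T_j .
\]
Since $g_{j+1}$ is $1$-Lipschitz, this proves the lower bound on $g_j$.

For the upper bound take $\alpha_j=\varphi/\sqrt\Gamma$ and $\beta_t=(u_{t-}-u_{t-}^\sharp)/\sqrt\Gamma$, approximated by their restrictions to finite sets. Then $u_t-v^j_t$ is the stochastic integral of $\zeta u_s^\sharp(w)G_w$. By \eqref{eq-iso} and \eqref{eq-sharp}, $T_j^5r_j^2+\E\|v^j_{t_{j+1}}-u_{t_{j+1}}\|\le1/T_j$.
\end{proof}

The next lemma is the central estimate. It holds for every potential $V$.

\begin{lemma}\label{lem-sens}
Let $0\le j\le J$. For a potential $V$ and a vector $u$ at time $t_{j+1}$ put $Du=\zeta u(w)G_w$ and $Dg=g_{j+1}(V',u+Du)-g_{j+1}(V,u)$. Then
\begin{gather}
|Dg|\le T_j^C\theta_j(1+\|u\|)+\|Du\|,\label{eq-sens1}\\
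\eta_0\int|Dg|^2\,d\nu\le T_j^C\big(\theta_j^2(1+\|u\|^2)+\|u^\sharp\|^2\big).\label{eq-sens2}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1: estimates at one time.} The potential enters \eqref{eq-cost} only through $\sqrt{\Gamma_y}$ and through the kernels
\[
k_y(r')=\sqrt{\Gamma_y}\,\zeta(y,r')G_y=-e_y(r')G_y,\qquad e_y(r')=\frac{\sqrt{\Gamma_y}}{r'+G(y,y)} .
\]
Functions of $r'$ are measured in $L^2(dr'/\pi)$, where $e_y$ is a unit vector. Write $B=B(y,w)$. Since $|DG(y,y)|=\kappa B\Gamma_y$, we have
\begin{gather*}
|D\sqrt{\Gamma_y}|\le\min(a_y,\kappa B)\sqrt{\Gamma_y},\qquad\|De_y\|\le C\min(1,\kappa B),\\
Dk_y=-(De_y)\,G_y-e_y'\,\zeta G(y,w)\,G_w .
\end{gather*}
Put $\iota_y=a_y+\min(1,\kappa B)$. Using \eqref{eq-ward}, \eqref{eq-kappa} and $\int\min(1,\kappa B)^2dr\le4B\Gamma_w$ we obtain
\begin{equation}\label{eq-iota}
|D\sqrt{\Gamma_y}|+\|Dk_y\|\le C\iota_y\sqrt{\Gamma_y},\qquad\eta\sum_y\Gamma_y\iota_y^2\le4,\qquad\eta\int\iota_y^2\,d\nu\le C .
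\end{equation}

Next let $\chi=(\chi_y)$ be a family, not depending on $(w,r)$, of numbers or of vector valued functions of $r'$. Put $\|\chi\|^2=\eta\sum_y\|\chi_y\|^2$. In the two cases define $Y(w,r)$ as $\eta\sum_y|\chi_y\,D\sqrt{\Gamma_y}|$ and as $\eta\sum_y|\langle\chi_y,Dk_y\rangle|$, respectively. We claim that
\begin{equation}\label{eq-Y}
Y\le C\|\chi\|,\qquad\eta\int Y^2\,d\nu\le C\|\chi\|^2 .
\end{equation}
The first bound follows from \eqref{eq-iota}. For the second, the terms with $D\sqrt{\Gamma_y}$ or $De_y$ contribute at most $C\kappa\,\eta\sum_y\sqrt{\Gamma_y}B\|\chi_y\|$ to $Y$. By Cauchy--Schwarz and \eqref{eq-ward}, the square of this is at most $C\kappa^2\eta\sum_yB\|\chi_y\|^2$. Its integral against $\eta\,d\nu$ is $C\|\chi\|^2$. The square of the remaining contribution is at most
\[
|\zeta|^2\,\Gamma_w\;\eta\sum_y\int|\langle\chi_y(r'),G_w\rangle|^2\,\frac{dr'}\pi .
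\]
Since $\int|\zeta|^2\Gamma_w\,dr/\pi=1$, the last inequality in \eqref{eq-ward} completes the proof of \eqref{eq-Y}.

\emph{Step 2: duality.} Restrict the controls to a fixed finite support. The bounds below do not depend on it, and \eqref{eq-sens1}, \eqref{eq-sens2} pass to the limit of large supports by Fatou's lemma. The controls now form a bounded closed convex subset of a Hilbert space. Hence there is an optimal control $c^*$ for $g_{j+1}(V,u)$.

Write the cost as $\Cc(X(V,u,c))$. Here $X$ is the list of all arguments of the functions $\rho_k$, $\|\cdot\|^2$ and $g_{J+1}$ in \eqref{eq-cost}. It is affine in $(u,c)$. The functional $\Cc$ is convex, differentiable and independent of $V$. Let $\Xi$ be its gradient at $X^*=X(V,u,c^*)$. Optimality says that $\Xi(X(V,u,c)-X^*)\ge0$ for all $c$. So, for all $c$ and all vectors $u'$, convexity gives
\[
\Cc(X(V',u',c))\ge\Cc(X^*)+\Xi\big(X(V',u',c)-X(V,u,c)\big).
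\]
For a bound in the other direction we use the control $c^*$ and Taylor's formula. Together these give
\begin{equation}\label{eq-dual}
|g_{j+1}(V',u')-g_{j+1}(V,u)|\le I_1+I_2+|\langle\chi,u'-u\rangle|+2T_{j+1}\|u'-u\|^2 .
\end{equation}
Here $\chi$ is the gradient with respect to $u$, so that $\|\chi\|\le1$, and
\[
I_1=\sup_c\big|\Xi\big(X(V',u,c)-X(V,u,c)\big)\big|,\qquad I_2=\sum_{k=j+1}^JT_k^C\,\E S_k,
\]
where, for the fixed control $c^*$,
\[
S_k=\E\Big[\|Dv^k_{t_k}\|^2+\|Dv^k_{t_{k+1}}\|^2+\int_{t_k}^{t_{k+1}}\big(\|Dv^k_t\|^2+\|\beta_tD\sqrt\Gamma\|^2\big)dt\,\Big|\,\Ff_{t_k}\Big].
\]
For $j=J$, \eqref{eq-dual} holds with $I_1=I_2=0$.

\emph{Step 3: bounds on $I_1$ and $I_2$.} We show that both have supremum norm and $L^2(\eta_0\nu)$ norm at most
\begin{equation}\label{eq-I}
\sum_{k>j}T_k^C\theta_k(1+\|u\|)\le T_j^C\theta_j(1+\|u\|).
\end{equation}
The optimal cost is at most $\|u\|$. So the components of $\Xi$ that are paired with block $k$ have $L^2$ norm at most $T_k^C(1+\|u\|)$. They do not depend on $(w,r)$.

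The change of $X$ on block $k$ consists of the vectors $\alpha_kD\sqrt\Gamma$ and $\beta D\sqrt\Gamma$, and of stochastic integrals of $\beta(y)Dk_y$. Stochastic integration is a contraction on the space of predictable integrands with squared norm $\E\int\eta_s\sum_y\|\chi_{s,y}\|^2ds$. Applying its adjoint to $\Xi$ turns the pairing with an integral into a pairing with the integrand. As $|\alpha_k|,|\beta|\le\theta_k$ for \emph{every} control, the contribution of block $k$ to $I_1$ is at most $\theta_k$ times expectations and time integrals of quantities $Y$ from Step~1. Now \eqref{eq-Y} and Minkowski's inequality give \eqref{eq-I} for $I_1$.

For $I_2$, put $m_k^2=\|v^k_{t_k}\|^2+\E[\int_{t_k}^{t_{k+1}}\|\beta_t\sqrt\Gamma\|^2dt\,|\,\Ff_{t_k}]$. By \eqref{eq-iota} and the It\^o isometry,
\[
S_k\le T_k^C\theta_k^2,\qquad\eta_0\int S_k\,d\nu\le T_k^Cm_k^2 .
\]
Hence the $L^2(\eta_0\nu)$ norm of $\E S_k$ is at most $T_k^C\theta_k\,\E m_k$. By \eqref{eq-gron}, $m_k\le T_k^C(\|v^k_{t_k}\|+r_k)$. Summing \eqref{eq-gron} over the earlier blocks shows that $\E\|v^k_{t_k}\|$ is at most $\|u\|+1$ plus the total cost. Thus $\E m_k\le T_k^C(1+\|u\|)$, which gives \eqref{eq-I} for $I_2$.

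\emph{Step 4: the change of $u$.} Inequality \eqref{eq-dual} with $u'=u$ and the Lipschitz property give $|Dg|\le I_1+I_2+\|Du\|$, and so \eqref{eq-sens1}. Combining this with \eqref{eq-dual} for $u'=u+Du$,
\[
|Dg|\le I_1+I_2+|\langle\chi,Du\rangle|+2T_{j+1}\min(\|Du\|^2,\|Du\|).
\]
For each component of $u$ put $b_w=|u(w)|^2/\Gamma_w$, so that $\|Du\|^2=\kappa^2b_w$. By \eqref{eq-ward},
\begin{align*}
\eta\int|\langle\chi,Du\rangle|^2d\nu&=\eta\sum_wb_w|\langle\chi,G_w\rangle|^2\le\theta_j^2+\|u^\sharp\|^2,\\
\eta\int\min(\|Du\|^4,\|Du\|^2)\,d\nu&\le\eta\sum_w|u(w)|^2\min(b_w,1)\le\theta_j^2\|u\|^2+\|u^\sharp\|^2 .
\end{align*}
This proves \eqref{eq-sens2}.
\end{proof}

We now return to the flow started from $V_0=0$ and apply these lemmas to its rows. The fraction of row $x$ that lies below level $z$ is
\[
\pi_x(t,z)=\Gamma_x^{-1}\,\|G_x\one_{Z(x,\cdot)<z}\|^2 .
\]
Let $\Aa^x_k$ be the event that
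\[
\pi_x(t_j,z_j)\le\ell_j^{-1/2}\quad\text{and}\quad|\Gamma_x(t_j)-1|\le\tfrac1{10}\qquad\text{for all }j\le k .
\]

\begin{prop}\label{prop-mart}
For every schedule there are covariant events $\Rr^x\in\Ff_{t_{J+1}}$, not depending on $\Psi$, with $\PP(\Rr^x)\ge1-C\ell^{-1/4}$ and the following property. For all $x,y,\Psi$ there is a square integrable martingale $M_t$, $0\le t\le t_{J+1}$, with non-random $M_0$, such that on $\Rr^x\cap\Rr^y$:
\begin{enumerate}[{\rm (i)}]
\item The jumps of $M$ and its predictable quadratic variation are at most $3e^{-\ell}$.
\item If $1\le k\le J+1$ and $\Aa^x_{k-1}\cap\Aa^y_{k-1}$ holds, then at time $t_k$
\[
|g_k(V_{t_k},(G_x,G_y))-M_{t_k}|+|\Gamma_x-1|\le C\ell^{-1/8}.
\]
\item If $\Aa^x_J$ holds, then at time $t_{J+1}$ the row $G_x$ is within $C\ell^{-1/8}$ of a vector bounded pointwise by $\theta_J\sqrt\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
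At time $t_j$ the vector $\varphi^x_j=G_x\one_{Z(x,\cdot)\ge z_j}\one_{\Gamma_x\le2}$ is flat. On $\Aa^x_j$ it satisfies $\|G_x-\varphi^x_j\|^2\le2\ell_j^{-1/2}$. Let $u=u^x_j=U_{t_j,t_{j+1}}\varphi^x_j$. Define $\Rr^x$ by the following conditions, for all $j\le J$.
\begin{enumerate}[(a)]
\item If $\Aa^x_j$ holds, then $\|G_x(t_{j+1})-u\|\le\ell_j^{-1/8}$.
\item $\big|\|u\|-\|\varphi^x_j\|\big|\le\ell_j^{-1/8}$.
\item $\E[\|u\|^2|\Ff_s]\le T_j$ and $\E[\|u^\sharp\|^2|\Ff_s]\le T_j^{-q/32}$ for all $s\in[t_j,t_{j+1}]$.
\item Every point $(s,w,r)$ of $\Pi$ in block $j$ satisfies $\E[\,\|\zeta u^\sharp(w)G_w\|\,|\Ff_{s-}]\le1/T_j$. Here $\zeta$ and $G$ are taken at time $t_{j+1}$, and the conditional expectation is computed for fixed $(s,w,r)$.
\end{enumerate}
Condition (a) fails with probability at most $2\ell_j^{-1/4}$, by \eqref{eq-U}. Condition (c) fails with probability at most $3/T_j$, by \eqref{eq-sharp} and Doob's inequality. The expected number of points violating (d) is at most $T_j^C\,\E\|u^\sharp\|^2\le1/T_j$. For (b), apply \eqref{eq-sens2} to the schedule ending at $t_{j+1}$, with $\Psi$ the norm. By the Clark--Ocone formula and \eqref{eq-sharp}, the standard deviation of $\|u\|$ given $\Ff_{t_j}$ is at most $1/T_j$. Its second moment is $\|\varphi^x_j\|^2$, so (b) fails with probability at most $1/T_j$. Summing over $j$ bounds $\PP(\Rr^x)$.

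Let $Y_j=g_{j+1}(V_{t_{j+1}},(u^x_j,u^y_j))$ and $M_0=g_0(0,(G_x(0),G_y(0)))$. On block $j$ put
\[
M_t=M_{t_j}+\E[Y_j|\Ff_t]-\E[Y_j|\Ff_{t_j}]=M_{t_j}+\int_{t_j}^t\E[DY_j|\Ff_{s-}]\,d\widetilde\Pi .
\]
By \eqref{eq-U}, $DY_j$ is the quantity $Dg$ of Lemma~\ref{lem-sens}. By \eqref{eq-sens2} and (c), block $j$ contributes at most $1/T_j$ to the predictable quadratic variation. For each component, $\|Du\|\le\theta_j+\|\zeta u^\sharp(w)G_w\|$. So \eqref{eq-sens1}, (c) and (d) bound the jumps in block $j$ by $3/T_j$. This proves (i).

Suppose that $\Aa^x_j\cap\Aa^y_j$ holds. By Lemma~\ref{lem-dp} and (a), the increments over block $j$ of $M$ and of the value at $(G_x,G_y)$ differ by at most $C\ell_j^{-1/8}$. By (a) and (b), the increment of $\|G_x\|$ is at most $C\ell_j^{-1/8}$. Summation gives (ii). For (iii) take the vector $u^x_J-(u^x_J)^\sharp$.
\end{proof}

\section{Concentration of the rows}\label{sec-conc}

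We call a schedule \emph{sharp} if $\pi_o(0,z_0)\le\ell^{-1/2}$ and if, at each time $t_j$ with $1\le j\le J$, the fraction $\pi=\pi_o(t_j,z_j)$ satisfies
\begin{equation}\label{eq-mott}
\E[\Gamma_o\,\pi(1-\pi)]+\bP_{t_j}(z_j-5\le Z_{01}<z_j)\le\ell_j^{-3/4}.
\end{equation}
This says that a row lies almost entirely on one side of the level $z_j$. It is a form of Mott's principle that localized and extended states do not coexist.

\begin{prop}\label{prop-dich}
Let $\ell$ be large. For a sharp schedule, either $\PP(\Aa^o_J)\ge1-\ell^{-1/5}$ or $\PP(\Aa^o_J)\le\ell^{-1/5}$. If $J\ge1$, then also
\[
\PP(\Aa^o_{J-1}\setminus\Aa^o_J)\le\tfrac54\,\bP_{t_J}(Z_{01}<z_J)+\ell^{-1/5}.
\]
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop-mart} with $x=y=o$ and $\Psi=0$. Let $\Omega'$ be the event that $\Rr^o$ holds, that $\sup_t|M_t-M_0|\le\frac1{10}$, and that at each time $t_j$, $1\le j\le J$,
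\[
\Gamma_o\,\pi(1-\pi)\le\tfrac1{20}\ell_j^{-1/2},\qquad\|G_o\one_{z_j-5\le Z(o,\cdot)<z_j}\|^2\le\tfrac1{20}.
\]
Stop $M$ when its predictable quadratic variation exceeds $3e^{-\ell}$. Then Doob's inequality and \eqref{eq-mott} give $\PP(\Omega')\ge1-C\ell^{-1/4}\ge1-\ell^{-1/5}$.

On $\Omega'\cap\Aa^o_J$, Lemma~\ref{lem-dp} shows that $g_J(V_{t_J},(G_o,G_o))\le C\ell^{-1/4}$. Hence $M_0\le\frac15$.

On $\Omega'\setminus\Aa^o_J$, let $k\ge1$ be the first index for which $\Aa^o_k$ fails. At time $t_k$ we still have $|\Gamma_o-1|\le\frac1{10}$, so $\pi>\ell_k^{-1/2}$. It follows that $\Gamma_o(1-\pi)\le\frac1{20}$, and so
\begin{equation}\label{eq-dead}
\|G_o\one_{Z(o,\cdot)<z_k-5}\|^2\ge\tfrac45 .
\end{equation}
These entries satisfy $|G(o,y)|^2\ge64\cdot2e^{-z_k}\Gamma_y$. So $G_o$ has distance at least $\frac78\sqrt{4/5}$ from every admissible vector $\alpha_k\sqrt\Gamma$. Thus $g_k(V_{t_k},(G_o,G_o))\ge\frac34$, and $M_0\ge\frac12$.

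Since $M_0$ is not random, one of these two events is null. This is the dichotomy. The last claim follows from \eqref{eq-dead} with $k=J$ and Markov's inequality.
\end{proof}

For $\Lambda\ge1$ let $\Tt$ be the event that $Z_{01},Z_{12},Z_{02}$ differ pairwise by at most $3\Lambda$. This is the event that the triple is a triangle of comparable entries.

\begin{prop}\label{prop-tri}
There are $\ell_*$, $d$ and $\eps>0$, depending only on $\Lambda$, with the following property. Suppose that $\|(1-P)\psi\|\le\eps\|\psi\|$ and $\sup_{N\in\Nn_d}\|\one_NP\|\le\eps$. If $\ell\ge\ell_*$ and a schedule has $\PP(\Aa^o_J)\ge1-\ell^{-1/5}$, then at $t=t_{J+1}$
\[
\bP_t(Z_{01}<3\Lambda)\le\tfrac1{100},\qquad\bP_t(\Tt)\le\tfrac1{100}.
\]
\end{prop}

\begin{proof}
Everything is evaluated at time $t$. The constants $c_\Lambda,C_\Lambda>0$ depend only on $\Lambda$. The symbol $o(1)$ denotes quantities that tend to $0$ as $\ell\to\infty$, at a rate depending only on $\Lambda$.

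\emph{Step 1: good vertices.} On $\Rr^x\cap\Aa^x_J$ we have $\Gamma_x=1+o(1)$. Since $\E\Gamma_x=1$, it follows that $\E|\Gamma_x-1|=o(1)$. By mass transport,
\[
\E\|G_x\one_{\Gamma>2}\|^2=\E[\Gamma_o\one_{\Gamma_o>2}]=o(1).
\]
So there are covariant events $\Gg_x\subset\Rr^x\cap\Aa^x_J$ in $\Ff_t$, of probability at least $1-p^2$ with $p=o(1)$, on which $\|G_x\one_{\Gamma>2}\|=o(1)$. Let $\Gg^*_x\subset\Gg_x$ be the event that $\PP(\Gg_x|\Ff_s)\ge1-p$ for all $s\le t$. By Doob's inequality it has probability at least $1-p$. Therefore, with $\bP_t$-probability $1-o(1)$, all three events $\Gg^*_{x_i}$ hold.

On $\Gg_o$, the entries with $Z(o,y)<3\Lambda$ exceed $2\theta_J\sqrt{\Gamma_y}$ in modulus when $\ell$ is large. By Proposition~\ref{prop-mart}(iii) their total mass is $o(1)$. This proves the first claim.

\emph{Step 2: overlaps.} On $\Tt$, if the three vertices are good, the numbers $|G(x_i,x_k)|$, $i<k$, are within a factor $K=4e^{3\Lambda/2}$ of each other. Let $\chi:\CC\to[0,1]$ be smooth, equal to $1$ for $1/K\le|\xi|\le2K$, and supported in $1/(2K)\le|\xi|\le4K$. For $h\in2^\ZZ$ put
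\[
O_h(w)=\eta h^2\sum_y\chi(G(o,y)/h)\,\chi(G(w,y)/h).
\]
Given a good pair $(x_0,x_1)=(o,w)$ with $h\le|G(o,w)|<2h$, the probability that $x_2$ is good and completes a triangle is at most $8K^2O_h(w)$. With $\vartheta=1/(3200K^2)$ this gives
\begin{equation}\label{eq-T1}
\bP_t(\Tt)\le o(1)+\tfrac1{400}+4\sum_{h,w}\eta h^2\;\PP\big(O_h(w)\ge\vartheta,\ \Gg^*_o\cap\Gg^*_w\big).
\end{equation}

Put $F_x(y)=h\chi(G(x,y)/h)\one_{\Gamma_x\le2}\one_{\Gamma_y\le2}$ and $\omega_h(x^{-1}y)=\E\langle F_x,F_y\rangle$. The function $\omega_h$ is non-negative and positive definite. We have $hF_x(y)\le4K^2|G(x,y)|^2$. Hence $O_h(w)=\langle F_o,F_w\rangle+o(1)$ on $\Gg_o\cap\Gg_w$, and
\begin{equation}\label{eq-T2}
p_h(w):=\PP\big(O_h(w)\ge\vartheta/4,\ \Gg_o\cap\Gg_w\big)\le8\,\omega_h(w)/\vartheta .
\end{equation}
The numbers $n_h=\eta h\sum_xF_x(o)$ satisfy $\sum_hn_h\le C_\Lambda$. So, by mass transport,
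\begin{equation}\label{eq-T3}
\sum_h\omega_h(o)\le C_\Lambda,\qquad\sum_{h,w}\eta h^2\omega_h(w)=\sum_h\E\,n_h^2\le C_\Lambda .
\end{equation}

\emph{Step 3: large overlaps occur at non-random places.} We claim that for each $(h,w)$
\begin{equation}\label{eq-T4}
p_h(w)\ge\tfrac12\qquad\text{or}\qquad\PP\big(O_h(w)\ge\vartheta,\ \Gg^*_o\cap\Gg^*_w\big)\le o(1)\,p_h(w).
\end{equation}
As a function of the pair $(G_o,G_w)$, the overlap $O=O_h(w)$ is non-negative and has a $C_\Lambda$-Lipschitz gradient. Both $O$ and its gradient vanish at $0$. So $O+C_\Lambda\|\cdot\|^2$ is convex. On the ball of radius $2$ we can therefore write $O=C_\Lambda(\Psi_1-\Psi_2)$ with $\Psi_1,\Psi_2$ as in Section~\ref{sec-cost}; they are made globally $1$-Lipschitz by infimal convolution with the norm. Proposition~\ref{prop-mart} now yields a martingale $M$ such that, on $\Gg_o\cap\Gg_w$, its jumps, its predictable quadratic variation and $|O-M_t|$ are all at most some $p'=o(1)$.

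If $M_0\ge\vartheta/2$, then the first alternative holds by Chebyshev's inequality. Otherwise let $\sigma$ be the first time at which $M\ge\vartheta/2$. Let $A\in\Ff_\sigma$ be the event
\[
\sigma\le t,\qquad M_\sigma\le\vartheta/2+p',\qquad\PP(\Gg_o\cap\Gg_w|\Ff_\sigma)\ge1-2p .
\]
It contains $\{O\ge\vartheta\}\cap\Gg^*_o\cap\Gg^*_w$. Apply Chebyshev's inequality to $M$ after time $\sigma$, stopped when its predictable quadratic variation exceeds $p'$. On $A$, with conditional probability $1-o(1)$, the event $\Gg_o\cap\Gg_w$ holds and $\vartheta/4\le O<\vartheta$. Thus $\PP(A)\le2p_h(w)$ and $\PP(A,\,O\ge\vartheta)\le o(1)\PP(A)$. This proves \eqref{eq-T4}.

\emph{Step 4: a subgroup.} Let $W_h=\{\omega_h\ge\vartheta/16\}$. By \eqref{eq-T1}--\eqref{eq-T4},
\[
\bP_t(\Tt)\le o(1)+\tfrac1{400}+4\sum_h\eta h^2|W_h| .
\]
Since $\omega_h\le\omega_h(o)$, at most $C_\Lambda$ of the sets $W_h$ are non-empty. Suppose that $\bP_t(\Tt)>\frac1{100}$. Then $\eta h^2|W_h|\ge c_\Lambda$ for some $h$, and \eqref{eq-T3} gives $\sum_w\omega_h(w)\le C_\Lambda|W_h|$. Lemma~\ref{lem-group} provides $d=d(\Lambda)$, $N\in\Nn_d$ and $x\in\G$ with
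\begin{equation}\label{eq-T5}
c_\Lambda\le\eta h^2\sum_{w\in xN}\omega_h(w)\le16K^4\;\E\sum_y\eta|G(o,y)|^2\,\one_{\Gamma_y\le2}\,\|\one_{xN}G_y\|^2 .
\end{equation}

On the other hand, $\|\one_{xN}G_y\|^2\le2\eps^2\Gamma_y+2\|(1-P)G_y\|^2$. By mass transport, $\operatorname{tr}X=\E X(o,o)$ is a trace on bounded covariant operators. Since $G_t$ is a martingale,
\[
\E\|(1-P)G_o\|^2=\operatorname{tr}\big((1-P)\,\eta\,GG^*\big)=\operatorname{tr}\big((1-P)\im G_0\big)=\frac{\|(1-P)\psi\|^2}{\|\psi\|^2}\le\eps^2 .
\]
One more mass transport bounds the right side of \eqref{eq-T5} by $C_\Lambda\eps^2$. For small $\eps$ this is a contradiction.
\end{proof}

\section{Conclusions}\label{sec-end}

It remains to construct sharp schedules of any length. The entropy inequality gives both \eqref{eq-mott} and the gain in flatness.

\begin{lemma}\label{lem-gain}
There is an absolute constant $C_1$ with the following property. Let $j\ge0$ and $z_+=6q\ell_j$, and let $\operatorname{av}_t$ be the average over a time interval of length $\ell_j$. Then, for every $\Lambda\ge1$,
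\begin{gather}
\operatorname{av}_t\int_0^{z_+}\E\big[\Gamma_o\,\pi_o(t,z)(1-\pi_o(t,z))\big]\,dz\le C_1,\label{eq-gain1}\\
\operatorname{av}_t\bP_t(3\Lambda\le Z_{01}\le z_+-3\Lambda)\le C_1/\Lambda+2e^{-\Lambda}+\operatorname{av}_t\bP_t(\Tt).\label{eq-gain2}
\end{gather}
\end{lemma}

\begin{proof}
In Lemma~\ref{lem-ent} take $f'=-1$ on $[0,z_+]$ and $f'=0$ outside $[-1,z_++1]$. Let $\bar Z=Z_{01}\vee Z_{12}$ and
\[
Y=\tfrac12\big(f(Z_{01})+f(Z_{12})\big)-f(Z_{02}\wedge Z^*)+(\bar Z-Z_{02})_+ .
\]
Given the environment and $x_1$, the expectation of $e^{Z_{12}-Z_{02}}$ is at most $\eta\sum_y\Gamma_yB(o,y)=1$. By symmetry, $\bE_te^{\bar Z-Z_{02}}\le2$. Since $0\le f\le z_++2$, Lemma~\ref{lem-ent} gives
\[
\operatorname{av}_t\bE_tY\le6q+C=:C_1 .
\]

As $Z^*\ge\bar Z$, we have $Y\ge\frac12|f(Z_{01})-f(Z_{12})|$. Seen from $x_1$, the vertices $x_0$ and $x_2$ are conditionally independent with the same law. So a level $z$ separates $Z_{01}$ from $Z_{12}$ with probability $2\E[\Gamma_o\pi_o(1-\pi_o)]$. This proves \eqref{eq-gain1}.

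Now let $3\Lambda\le Z_{01}\le z_+-3\Lambda$. If $|Z_{01}-Z_{12}|\ge2\Lambda$, then $Y\ge\Lambda$. Otherwise $Z^*\ge\bar Z+\Lambda$ and $\bar Z+\Lambda\le z_+$, and there are three cases. If $Z_{02}\ge\bar Z+\Lambda$, then again $Y\ge\Lambda$. If $|Z_{02}-\bar Z|<\Lambda$, then $\Tt$ occurs. The case $Z_{02}\le\bar Z-\Lambda$ has probability at most $2e^{-\Lambda}$. This proves \eqref{eq-gain2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main2}]
We first fix the constants. Put $\Lambda=100C_1$, and take $\ell_*,d,\eps$ from Proposition~\ref{prop-tri}. Fix a large absolute constant $\ell\ge\ell_*$, and put $z_0=q\ell$ and $\eps_0=\min(\eps,1/\ell)$. Choose $d(L)\ge d$ and $\eps(L)\le\eps$ so that Lemma~\ref{lem-flat0} applies with $\theta=e^{-z_0/2}$.

Let $E$ satisfy \eqref{eq-adm}. We construct times $t_j\to\infty$ and levels $z_j$ such that, for every $J$, the schedule is sharp and
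\begin{equation}\label{eq-ind}
\PP(\Aa^o_J)\ge1-\ell^{-1/5}.
\end{equation}
For $J=0$, Lemma~\ref{lem-flat0} gives $\pi_o(0,z_0)\le(2\eps_0+\theta)^2\le\ell^{-1/2}$. So $\Aa^o_0$ holds surely.

Suppose that the construction has been done up to $J$. Choose $t$ uniformly in $[t_J+\ell_J,t_J+2\ell_J]$ and, independently, $z$ uniformly in $[2q\ell_J,4q\ell_J]$. Proposition~\ref{prop-tri} applies to each such $t$, and $4q\ell_J\le z_+-3\Lambda$. By \eqref{eq-gain2}, the mean of $\bP_t(Z_{01}<z)$ is at most $\frac1{20}$. By \eqref{eq-gain1}, the mean of the left side of \eqref{eq-mott}, evaluated at $(t,z)$, is at most $(C_1+5)/(2q\ell_J)$. By Markov's inequality there is a pair $(t_{J+1},z_{J+1})$ that satisfies both \eqref{eq-mott} and $\bP_{t_{J+1}}(Z_{01}<z_{J+1})\le\frac14$.

The extended schedule is sharp. The last statement of Proposition~\ref{prop-dich} gives
\[
\PP(\Aa^o_{J+1})\ge1-\tfrac5{16}-2\ell^{-1/5}>\ell^{-1/5}.
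\]
The dichotomy now yields \eqref{eq-ind} for $J+1$.

The non-negative martingale $\Gamma_o(t)$ converges almost surely. By \eqref{eq-ind} its limit is at least $\frac9{10}$ with probability at least $\frac12$. This holds for every $E\in I$, and the process $V_t$ does not depend on $E$.

Finally, let $\mu_o$ be the random spectral measure of $H_\lb$ at $\delta_o$. By Lloyd's formula, $\E[\mu_o|\Ff_t]$ has the density $\gamma\Gamma_o(t)/\pi$ as a function of $E$. This is the density of the finite measure $d\PP\,\mu_o(dE)$ with respect to $d\PP\,dE$ on the product of $\Ff_t$ with the Borel sets of $I$. By the martingale convergence theorem for densities, it converges almost everywhere to the density of the absolutely continuous part, which is $\im R(o,o;E+i0)/\pi$. This proves the theorem.
\end{proof}

\appendix

\section{Two It\^o estimates}\label{app-ito}

Both proofs apply It\^o's formula to a $C^2$ function $F$ of finitely many square integrable martingales of the form \eqref{eq-U}. The drift is $\eta\int\operatorname{Rem}\,d\nu$, where $\operatorname{Rem}$ is $DF$ minus its linear part. The $\Gamma_y$ stay away from $0$ on bounded time intervals. The functions $F$ are dominated by a multiple of the square of one of the martingales, and the bounds below show that $\operatorname{Rem}$ is absolutely integrable. So we may take expectations.

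From $\Gamma_y=\|G_y\|^2$ we have
\[
|D\Gamma_y|\le(2a_y+a_y^2)\Gamma_y,\qquad\Gamma'_y\ge\frac{(1+a_y^2)\Gamma_y}{Q_y},\qquad Q_y:=\frac{1+a_y^2}{(1-a_y)^2}.
\]
Under the probability measure $\kappa^2dr/(\pi\Gamma_w)$, the number $\kappa$ is the cosine of an angle uniformly distributed in $(-\frac\pi2,\frac\pi2)$. Hence $|1-a_y|\le s$ has probability at most $C\sqrt s$, whatever the value of $B(y,w)$. It follows that
\begin{equation}\label{eq-Q}
\int\kappa^2\big(Q_y^{1/8}+\log(1/\kappa)\big)\frac{dr}\pi\le C\Gamma_w .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem-prop}]
Let $h(b)=(b/(1+b))^{1/8}$ and $F(\xi,\Gamma)=|\xi|^2h(|\xi|^2/\Gamma)$. We have $h(cb)\le c^{1/8}h(b)$ for $c\ge1$, and
\[
|\partial_\xi^k\partial_\Gamma^lF|\le C|\xi|^{2-k}\,\Gamma^{-l}\,h(|\xi|^2/\Gamma),\qquad k+l\le2 .
\]
Apply this to $(\xi,\Gamma)=(u(y),\Gamma_y)$. Put $b_y=|u(y)|^2/\Gamma_y$ and $\bar b=b_y\vee b_w$. Then $|Du(y)|^2=a_y^2\Gamma_yb_w$. We claim that
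\[
|\operatorname{Rem}|\le C\,a_y^2\,Q_y^{1/8}\,\Gamma_y\,\bar b\,h(\bar b).
\]
For $a_y\le\frac12$ this is Taylor's formula. For $a_y>\frac12$, the old value, the linear part and the new value each obey the bound. For the new value use $|u'(y)|^2\le2(1+a_y^2)\Gamma_y\bar b$ and $b_y'\le2Q_y\bar b$.

Let $\Phi=\eta\sum_yF(u(y),\Gamma_y)\le\|u\|^2$. By \eqref{eq-Q} and \eqref{eq-ward}, its drift is at most
\[
C\eta^2\sum_{y,w}\Gamma_y\Gamma_wB(y,w)\big(b_yh(b_y)+b_wh(b_w)\big)=2C\Phi .
\]
So $\E[\Phi_t|\Ff_s]\le e^{2C(t-s)}b^{1/8}\|\varphi\|^2$. It remains to use $h(\theta^2)\ge\frac12\theta^{1/4}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-ent}]
Consider $F=|\xi|^2f(Z)$ as a function of $\xi=G(o,y)$, $\Gamma_o$ and $\Gamma_y$, where $Z=Z(o,y)$. Write $B_1=B(o,w)$ and $B_2=B(w,y)$. For the triple $(o,w,y)$ we have $e^{-Z^*}=(B_1\wedge1)(B_2\wedge1)$ and $|D\xi|^2=\kappa^2B_1B_2\Gamma_o\Gamma_y$. Put
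\[
\mathcal E=|D\xi|^2+|\xi|^2(a_o^2+a_y^2),\qquad\Upsilon=1+\log(Q_oQ_y/\kappa^2).
\]
We claim that
\begin{equation}\label{eq-rem}
\operatorname{Rem}\le|D\xi|^2f(Z\wedge Z^*)+C\mathcal E\Upsilon .
\end{equation}
If $df$ denotes the linear part of the change of $f(Z)$, then
\[
\operatorname{Rem}=|D\xi|^2f(Z)+|\xi'|^2\big(f(Z')-f(Z)\big)-|\xi|^2df .
\]
If $|D\xi|\le|\xi|/2$ and $a_o,a_y\le\frac12$, the sum of the last two terms is $O(\mathcal E)$ by Taylor's formula. As $f$ is non-increasing, \eqref{eq-rem} follows.

Otherwise $|\xi|^2\le4\mathcal E$, so $|\xi'|^2$ and $|\xi|^2df$ are $O(\mathcal E)$. Moreover
\[
e^{-Z'}\le2Q_oQ_y\,\frac{e^{-Z}+\kappa^2B_1B_2}{(1+\kappa^2B_1)(1+\kappa^2B_2)}\le\frac{4Q_oQ_y}{\kappa^2}\,e^{-(Z\wedge Z^*)} .
\]
Hence $f(Z')-f(Z)\le m+2\Upsilon$, where
\[
0\le m:=f(Z\wedge Z^*)-f(Z)\le(Z-Z^*)_+\le\log_+\frac{|D\xi|^2}{\kappa^2|\xi|^2}.
\]
Finally, $|\xi'|^2m\le|D\xi|^2m+(|\xi|^2+2|\xi||D\xi|)m\le|D\xi|^2m+C\mathcal E\Upsilon$. This proves \eqref{eq-rem}. In both cases we also have $|\operatorname{Rem}|\le C(1+\sup|f|)\mathcal E$.

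Now $\bE_tf(Z_{01})=\eta_t\,\E\sum_yF$. Differentiating $\eta_t$ gives $-\bE_tf(Z_{01})$. After summation over $y$ and integration against $\eta^2d\nu\,d\PP$, the first term in \eqref{eq-rem} gives exactly $\bE_tf(Z_{02}\wedge Z^*)$. The second gives at most $C\,\E\Gamma_o=C$, by \eqref{eq-Q} and \eqref{eq-ward}.
\end{proof}

\section{Positive definite functions with a large level set}\label{app-group}

We use two theorems on finite non-empty subsets $A,B$ of an arbitrary group. In both, the constants $c_K,C_K>0$ depend only on $K$.

The first is the Balog--Szemer\'edi--Gowers theorem in the form of \cite[\S5]{Tao}. Suppose that $ab=a'b'$ has at least $|A|^{3/2}|B|^{3/2}/K$ solutions with $a,a'\in A$ and $b,b'\in B$. Then there are $A'\subset A$ and $B'\subset B$ with $|A'|\ge c_K|A|$, $|B'|\ge c_K|B|$ and $|A'B'|\le C_K|A|^{1/2}|B|^{1/2}$.

The second is \cite[Corollary~1.7]{BGT}. If $|AB|\le K|A|^{1/2}|B|^{1/2}$, then $A$ is covered by $C_K$ right cosets of a subgroup $N$. Moreover $N$ has a finite normal subgroup whose quotient is nilpotent, with step and number of generators at most $C_K$. In particular, $N$ has polynomial growth of degree bounded in terms of $K$.

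\begin{lemma}\label{lem-group}
For $K\ge1$ there are $c>0$ and $d$, depending only on $K$, with the following property. Let $\omega\ge0$ be a positive definite function on $\G$ with $\omega(o)\le K$. Let $W$ be a finite non-empty set such that $\omega\ge1/K$ on $W$ and $\sum_x\omega(x)\le K|W|$. Then $|W\cap xN|\ge c|W|$ for some $x\in\G$ and $N\in\Nn_d$.
\end{lemma}

\begin{proof}
Write $\omega(x^{-1}y)=\langle f_x,f_y\rangle$ with vectors $f_x$ in a Hilbert space. Then
\[
\sum_{x,y\in W}\omega(x^{-1}y)=\Big\|\sum_{x\in W}f_x\Big\|^2\ge\frac1K\Big|\Big\langle f_o,\sum_{x\in W}f_x\Big\rangle\Big|^2\ge\frac{|W|^2}{K^3}.
\]
Since $\omega\le K$, at least $|W|^2/(2K^4)$ pairs have $x^{-1}y$ in the set $\{\omega\ge1/(2K^3)\}$. This set has at most $2K^4|W|$ elements. By Cauchy--Schwarz, the equation $x^{-1}y=x'^{-1}y'$ has at least $|W|^3/(8K^{12})$ solutions in $W$. Apply the first theorem to $A=W^{-1}$ and $B=W$, and the second to $A'$ and $B'$. Then a right coset of some $N\in\Nn_d$ contains at least $c|W|$ elements of $W^{-1}$. Taking inverses finishes the proof.
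\end{proof}

\end{document}
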